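\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}

\begin{document}

\title{On the behavior of area-minimizing hypersurfaces at an edge of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
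We show that the Hardt--Simon boundary regularity theorem does not extend to piecewise smooth boundaries. For every sufficiently small angle, two half-planes in $\RR^8$ which meet at that angle bound a non-flat area-minimizing hypercone. The same singularity occurs in the partially free Plateau problem, where the fixed boundary meets the supporting hyperplane.
\end{abstract}

\section{Introduction}

In \cite{HS}, Hardt and Simon settled the question of boundary regularity for the oriented Plateau problem in codimension one. They considered an area-minimizing integral $n$-current $T$ in $\RR^{n+1}$ whose boundary is a submanifold of class $C^{1,\gamma}$, taken with multiplicity one, and proved that near every boundary point the support of $T$ is a $C^1$ hypersurface, with or without boundary. Their theorem holds in all dimensions, although interior singularities appear as soon as $n \ge 7$ (see \cite{BDG}, \cite{Lawson}). At its heart is a classification of blow-ups: an area-minimizing cone bounded by an $(n-1)$-plane is contained in a hyperplane.

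The theorem has been extended to boundaries with multiplicity by White \cite{White} and to Riemannian manifolds by Steinbr\"uchel \cite{St}. Tangentially immersed boundaries were studied by Rosales \cite{Ros}. For higher codimension we refer to \cite{A2} and \cite{DDHM}.

Less is known when the boundary is only piecewise smooth. For parametric surfaces in $\RR^3$, Dziuk \cite{Dz} obtained asymptotic expansions at the corners of the contour. Similar expansions hold where a fixed boundary meets a free boundary (see M\"uller \cite{Mu} and the references therein). In higher dimensions the available results rely on convexity. Edelen and Wang \cite{EW} proved that a minimal graph over a proper convex subdomain of $\RR^n$ with affine boundary values is flat. Fleschler \cite{Fl} proved uniqueness of tangent cones and regularity along right-angled edges, in any codimension, under a barrier assumption. The free boundary theories of Gr\"uter \cite{Gr} and of Edelen and Li \cite{EL} do not cover the points where a fixed boundary reaches the support.

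As far as we know, it has remained open whether, with no barrier, the tangent cones at an edge of the boundary must be flat. Edges are the decisive case. On the faces flatness follows from \cite{HS}, while along deeper strata the blow-up of the boundary itself need not lie in a hyperplane. In this paper we answer the question in the negative.

Write the points of $\RR^{n+1}$ as $(x,y) \in \RR^3 \times \RR^{n-2}$, and for $\al \in (0,\pi)$ consider the planar wedge
\[
W = W_\al \coloneqq \{(x,y) : x_3 = 0,\ |x_2| < x_1 \tan(\al/2)\},
\]
oriented by the normal $-e_3$. Its boundary $\Gamma$ consists of two half-planes, which meet at the angle $\al$ along the \emph{edge} $\{x = 0\}$.

\begin{definition}
An area-minimizing cone $T$ with $\partial T = \partial \cur{W}$ is \emph{flat} if its support lies in a hyperplane. By the constancy theorem, this means that $T - \cur{W}$ is an integer multiple of the hyperplane $\{x_3 = 0\}$.
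\end{definition}

\begin{thm}
\label{main}
There exists $\al_0 > 0$ such that for every $\al \in (0,\al_0)$ there is an area-minimizing cone $T_\al$ in $\RR^8 = \RR^3 \times \RR^5$, with $\partial T_\al = \partial \cur{W_\al}$, which has the following properties:
\begin{itemize}
\item[$(i)$] away from the edge, $T_\al$ is a smooth embedded hypersurface with boundary, taken with multiplicity one, and no open piece of it lies in a hyperplane;
\item[$(ii)$] at every point of the edge other than the origin, its only tangent cone is $\cur{W_\al}$;
\item[$(iii)$] its support is invariant under $O(5)$ and under the reflection $x_2 \mapsto -x_2$;
\item[$(iv)$] as $\al \to 0$, $T_\al$ converges as a current to the Lawson cone $\{|y|^2 = 2|x|^2\}$.
\end{itemize}
In particular, for every $n \ge 7$ the area-minimizing current $T_\al \times \cur{\RR^{n-7}}$ has non-flat tangent cones on an $(n-7)$-dimensional subset of the edge.
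\end{thm}

Our second result concerns mixed boundary conditions. Let $\Pi \coloneqq \{x_2 = 0\}$ and $H \coloneqq \Gamma \cap \{x_2 > 0\}$, so that the half-plane $H$ meets $\Pi$ at the angle $\al/2$.

\begin{thm}
\label{free}
Let $n \ge 7$ and $\al \in (0,\al_0)$. There is a cone $T^+$ in the half-space $\{x_2 \ge 0\} \subset \RR^{n+1}$, not contained in a hyperplane, whose boundary in $\{x_2 > 0\}$ is $\cur{H}$ and which minimizes area with free boundary on $\Pi$. That is, its mass cannot be decreased by adding a compactly supported integral current $R$ in $\{x_2 \ge 0\}$ with $\spt \partial R \subset \Pi$.
\end{thm}

We do not decide whether non-flat cones exist for $3 \le n \le 6$, or for angles which are not small.

The cone $T_\al$ resolves the crossing of the Lawson cone with the thin wedge $W_\al$. In suitable coordinates it is a graph over a two-sphere with a short slit, and it takes opposite extreme values on the two sides of the slit, in the manner of Jenkins and Serrin \cite{JS}. Its link is unstable, so we find it by a degree argument, applied to a penalized scheme modeled on that of Almgren, Taylor, and Wang \cite{ATW}.

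The delicate point is minimality. The curvature of the link blows up near the crossing as $\al \to 0$, which rules out curvature criteria such as Lawlor's \cite{Lawlor}. We use a sub-calibration in the sense of De Philippis and Paolini \cite{DP}; for the Lawson cone itself one was given by Liu \cite{Liu}. As in \cite{Lawlor}, we tilt the normal toward the radial direction. However, we tilt only one of its components and freeze the others, so that the curvature drops out of the divergence. This works except in a thin region adjacent to $W$, where the field is corrected with the help of the boundary Harnack principle.

\subsection{Plan of the paper}
Section 2 lists the classical results that we use. In Section 3 we reduce the problem to an equation on the sphere and construct the tilted field. Section 4 solves a truncated version of the equation, and in Section 5 we remove the truncation and describe the resulting cone. The sub-calibration is built in Section 6. Section 7 contains the proofs of Theorems \ref{main} and \ref{free}.

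\section{Background results}

We begin with Allard's interior and boundary regularity theorems. Let $\omega_7$ denote the volume of the unit ball of $\RR^7$.

\begin{thm}[\cite{A1}, \cite{A2}]
\label{allard}
For every $\varepsilon > 0$ there are $\delta, \theta > 0$ with the following property. Let $V$ be an integral $7$-varifold in $B_1 \subset \RR^8$ with $0 \in \spt V$.
\begin{itemize}
\item[$(i)$] If $V$ is stationary and has mass at most $(1+\delta)\omega_7$, then $\spt V \cap B_\theta$ is a $C^1$ graph of slope at most $\varepsilon$ over a hyperplane.
\item[$(ii)$] If $V$ is stationary outside a $6$-plane $L \ni 0$ and has mass at most $(1+\delta)\omega_7/2$, then $\spt V \cap B_\theta$ is such a graph over a half-hyperplane, with boundary $L$.
\end{itemize}
\end{thm}

The next statement combines the Harnack inequality up to the boundary (see \cite{BCN}) with Hopf's lemma and the Schauder estimates.

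\begin{thm}
\label{harnack}
Let $\psi(a,t) > 0$ be a classical solution of a homogeneous linear uniformly elliptic equation with H\"older continuous coefficients in $(-\frac12,\frac12) \times (-2,2)$, which vanishes for $a = \pm\frac12$. Then for $|t| \le 1$
\[
C^{-1}(1-4a^2) \le \frac{\psi(a,t)}{\psi(0,0)} \le C(1-4a^2), \qquad |\partial_t \psi| \le C\psi,
\]
where $C$ depends only on the ellipticity and on the H\"older norms of the coefficients.
\end{thm}

\begin{thm}[see Part III of \cite{Maggi}]
\label{almost}
Let $E$ be a set of locally finite perimeter in a smooth Riemannian three-manifold. Suppose that, locally, $P(E) \le P(E') + C|E \triangle E'|$ for all compact perturbations $E'$ of $E$. Then $\partial E$ is a surface of class $C^{1,\gamma}$.
\end{thm}

\begin{thm}[Leray--Schauder \cite{LS}]
\label{LS}
Let $\mathcal{U}$ be an open ball in a Banach space and let $(\theta,v) \mapsto \Phi_\theta(v)$ be continuous and compact on $[0,1] \times \overline{\mathcal{U}}$, with no fixed points on $\partial \mathcal{U}$. If $\deg(\operatorname{Id} - \Phi_0, \mathcal{U}, 0) \neq 0$, then there is a connected set of pairs $(\theta,v)$ with $\Phi_\theta(v) = v$ which meets both $\{\theta = 0\}$ and $\{\theta = 1\}$.
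\end{thm}

\section{Symmetric cones and tilted fields}

From now on $n = 7$. We use the coordinates
\[
|x| = r\cos\ph, \qquad |y| = r\sin\ph, \qquad \omega = x/|x| \in \Sp^2, \qquad \tanh t = \sin\ph.
\]
The \emph{axis} $\{y = 0\}$ corresponds to $t = 0$ and the edge to $t = \infty$. Set
\[
I \coloneqq \cos^2\ph\,\sin^4\ph, \qquad k \coloneqq \partial_t \log I = \frac{4}{\sin\ph} - 6\sin\ph.
\]
The function $k(t)$ decreases from $\infty$ to $-2$. It vanishes at the value $t_* \approx 1.146$ corresponding to the angle $\ph_* \approx 0.955$ with $\sin^2\ph_* = 2/3$.

An $O(5)$-invariant cone corresponds to a surface in the product $\Sp^2 \times (0,\infty)$, and its area in the unit ball is a constant multiple of the integral of $I$ over that surface. Let $e_r$, $e_t$ be the unit vectors in the directions of increasing $r$, $t$. If $Z = \xi + p\,e_t + p'e_r$, where $\xi$ is tangent to $\Sp^2$ and $\xi, p, p'$ depend only on $(\omega,t)$, then
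\begin{equation}
\label{D}
\D Z \coloneqq |x|\dive_{\RR^8} Z = \dive_{\Sp^2}\xi + \partial_t p + kp + 7p'\cos\ph.
\end{equation}
The cone $\{t < u(\omega)\}$ has outer normal $\nu = \sigma_0e_t - \sigma$, where $\sigma_0 \coloneqq (1+|\nabla u|^2)^{-1/2}$ and $\sigma \coloneqq \sigma_0\nabla u$. Its boundary is therefore minimal if and only if
\begin{equation}
\label{eq}
\dive\sigma = k(u)\,\sigma_0.
\end{equation}

Given two numbers $t$, $u$, let $\ph$, $U$ be the corresponding angles and define
\[
\beta(t,u) \coloneqq \max\left\{\tfrac72(\ph - U),\ \ph - \tfrac{\pi}{2}\right\}.
\]
For a solution $u$ of (\ref{eq}) we consider the unit field
\begin{equation}
\label{Z1}
Z_1 \coloneqq -\sigma + \sigma_0(\cos\beta\, e_t + \sin\beta\, e_r), \qquad \beta = \beta(t,u(\omega)).
\end{equation}
It equals $\nu$ on $\{t = u\}$, and by (\ref{D}) and (\ref{eq})
\[
\D Z_1 = \sigma_0\,G(t,u), \qquad G(t,u) \coloneqq \partial_t\cos\beta + k(t)\cos\beta + 7\cos\ph\sin\beta - k(u).
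\]

\begin{lem}
\label{tilt}
There exist $\ell \in (0,1/100)$ and $c > 0$ such that $(t-u)G(t,u) \ge 0$ for all $t > 0$ and $u \ge t_* - 6\ell$. If in addition $u \le t_*$, then $|G(t,u)| \ge c\min\{|t-u|,1\}$.
\end{lem}

\begin{proof}
If $\ph < (7U-\pi)/5$, then $\beta = \ph - \pi/2$, $t < u$, and $G = -2 - k(u) < 0$. In the remaining region $\beta = 7d/2$ with $d \coloneqq \ph - U$, and
\[
G = k(t)\cos\beta + \tfrac72\cos\ph\sin\beta - k(u).
\]
We assume first that $U \ge \ph_*$, and we allow $\ph = \pi/2$. Put
\[
\tau = \sin\ph, \quad \tau_0 = \sin U, \quad X = \cot\ph, \quad Y = \tan\frac{7d}{4}, \quad \kappa = 6 - \frac{4}{\tau\tau_0}.
\]
We have $k(t) - k(u) = -(12-\kappa)(\tau - \tau_0)$, $k(t) + k(u) = -\kappa(\tau+\tau_0)$, and $\tau - \tau_0 = \cos\ph\sin d + \tau(1-\cos d)$. Hence
\begin{equation}
\label{N}
N \coloneqq \frac{(1+Y^2)G}{\tau} = X\big(7Y - (12-\kappa)\sin d\big) + \kappa Y^2\Big(1+\frac{\tau_0}{\tau}\Big) - (12-\kappa)(1-\cos d).
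\end{equation}
The concavity of the sine, the bound $\tau_0^2 \ge 2/3$, and $2/(\tau\tau_0) \le \tau^{-2} + \tau_0^{-2}$ give
\[
\frac{\tau_0}{\tau} \le 1 - dX, \qquad 2 \ge \kappa \ge 6\Big(1-\frac{\tau_0}{\tau}\Big) \ge 6dX, \qquad \kappa \ge 1 - 2X^2.
\]
Moreover, $7|Y| \ge \frac{49}{4}|d| + 12|d|^3$.

\emph{Case 1:} $d > 0$. Here $\kappa > 0$ and $\tau_0/\tau > 4/5$, so that
\[
N > d\left[X\big(\tfrac14 + \kappa + 12d^2\big) - 6d(1-\kappa)\right].
\]
Thus $N > 0$ if $\kappa \ge 1$. If $\kappa < 1$, put $b = 6dX \le \kappa$. Since $X^2 \ge (1-\kappa)/2$, the bracket multiplied by $X$ is at least
\[
(1-\kappa)\big(\tfrac18 + \tfrac{\kappa}{2} - b\big) + \tfrac13b^2.
\]
This is positive if $\frac18 + \frac\kappa2 \ge b$. Otherwise it is at least $(1-b)(\frac18 - \frac b2) + \frac13b^2 = \frac18 - \frac58b + \frac56b^2 > 0$.

\emph{Case 2:} $d = -s < 0$ and $\kappa \ge 0$. From $\ph \ge (7U-\pi)/5$ we get
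\begin{equation}
\label{range}
s < \tfrac14, \qquad \tfrac65 > X \ge \tan\tfrac{7s}{2} = \frac{2|Y|}{1-Y^2}.
\end{equation}
Regard the right-hand side of (\ref{N}) as an affine function of $\kappa \in [0,2]$. It is negative at $\kappa = 0$, because $7|Y| > 12s$. At $\kappa = 2$ its opposite is at least
\[
X(7|Y| - 10s - 2Y^2s) - 4Y^2 + 10(1-\cos s).
\]
Since $7|Y| - 10s - 2Y^2s \ge (7|Y|-10s)(1-Y^2)$, this is at least
\[
10\big(Y^2 - 2|Y|s + 1 - \cos s\big) \ge 10\big(\tfrac{1}{16}s^2 - \tfrac{1}{24}s^4\big) > 0.
\]
Hence $N < 0$.

\emph{Case 3:} $d = -s < 0$ and $\kappa < 0$. The bounds (\ref{range}) still hold, and
\[
-N \ge Xs\big(\tfrac14 + 12s^2 - 6sX\big) + 5.9s^2 \ge s^2(3X - 6X^2 + 5.9) > 0.
\]

Finally, $G/d$ is a smooth function of $(\ph,U)$ which equals $\frac14\cos\ph_*$ at $\ph = U = \ph_*$. It is therefore positive on the compact segment $U = \ph_*$, $(7U-\pi)/5 \le \ph \le \pi/2$, and bounded away from zero in a neighborhood of it. This gives $\ell$ and $c$.
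\end{proof}

We fix $\ell$ as in the lemma and set
\[
t_i \coloneqq t_* - (7-i)\ell, \qquad i = 1,\dots,6.
\]

\section{A truncated Dirichlet problem}

Let $S \coloneqq \{\omega_3 = 0,\ \omega_1 \ge \cos(\al/2)\}$ be the slit corresponding to $W$. Denote its endpoints by $\omega^\pm$, and put
\[
\Omega \coloneqq \Sp^2 \setminus S, \qquad B \coloneqq \{\omega_1 \ge \cos(\al/2)\}, \qquad B^\pm \coloneqq B \cap \{\pm\omega_3 > 0\}.
\]
For a function or a field, the superscripts $\pm$ denote traces from $\{\pm\omega_3 > 0\}$. We look for a solution of (\ref{eq}) with $u^+ = 0$ and $u^- = \infty$, and we first truncate the weight at both ends.

Let $q \coloneqq \frac15\sin^5\ph \in [0,\frac15]$, so that $dq = I\,dt$ and $dI/dq = k$. Let $q_*$ correspond to $t_*$. A smooth function $J \colon \RR \to (0,\infty)$ of $q$ is \emph{admissible} if:
\begin{itemize}
\item $J = I$ on the interval corresponding to $\frac12 \le t \le 2$;
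\item $J' \ge 0$ to the left of $q_*$, and $-2 \le J' \le 0$ to the right;
\item $J'$ has compact support in $(0,\frac15)$.
\end{itemize}
These functions form a convex set. Given $J$, in this section we define $t$ by $dq = J\,dt$, $t(q_*) = t_*$, and we let $k(t) \coloneqq J'(q)$. This changes nothing for $\frac12 \le t \le 2$. We write $t_- = t(0)$ and $t_+ = t(\frac15)$. Functions $v$ and $u$ are always related by $u = t(v)$. The constants $c$, $C$ are independent of $\al$ and $J$, and $\|\cdot\|$ is the norm of $L^2(\Sp^2)$.

\subsection{Regularity of fixed points}

Let $P$ denote the perimeter in $\Omega \times \RR$ with weight $J$. For $v \in BV(\Sp^2;[0,\frac15])$ define
\[
\A(v) \coloneqq \int_\Omega \sqrt{J(v)^2 + |Dv|^2} + \int_S \big(v^+ + \tfrac15 - v^-\big),
\]
where the first term stands for $P(\{t < u\})$. As for the usual area functional (see Chapter 14 of \cite{Giusti}),
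\begin{equation}
\label{dual}
\A(v) = \sup\left\{\int_\Omega \big(\sigma_0J(v) - v\dive\sigma\big) + \frac15\int_S \sigma^-\cdot e_3\right\}.
\end{equation}
The supremum is over the pairs with $\sigma_0^2 + |\sigma|^2 \le 1$ which are smooth up to each side of $S$ and vanish near $\omega^\pm$. Thus $\A$ is lower semicontinuous, and $\A + \frac\Lambda2\|\cdot\|^2$ is convex whenever $\Lambda \ge \sup|J''|$. For such $\Lambda$ and $h \in L^2$, let $\Phi(h)$ be the unique minimizer of
\[
v \mapsto \A(v) + \Lambda\|v-h\|^2.
\]
By strong convexity, $\Phi$ depends continuously on $h$, $J$, and $\Lambda$. It is compact, because it maps bounded sets to bounded subsets of $BV \cap L^\infty$. By uniqueness, it preserves evenness in $\omega_2$.

On a surface $M \subset \Sp^2 \times \RR$ which is minimal for the weight $J$, let $\LL \coloneqq \Delta_M + k\nabla_Mt\cdot\nabla_M$ and $\nu_t \coloneqq \nu\cdot e_t$. For an ambient function $f$ we have $\LL f = \operatorname{tr}_{TM}D^2f + k\partial_tf$. From this, and from the Jacobi equation for vertical translations,
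\begin{equation}
\label{jac}
\LL\omega_i + (1+\nu_t^2)\omega_i = 0, \qquad \LL\nu_t + \big(|A_M|^2 + (1+k')(1-\nu_t^2)\big)\nu_t = 0.
\end{equation}

\begin{lem}
\label{reg}
If $\Phi(v) = v$, then $u$ is smooth in $\Omega$ and up to each side of $S \setminus \{\omega^\pm\}$. It solves $(\ref{eq})$, with $u^+ = t_-$ and $u^- = t_+$.
\end{lem}

\begin{proof}
\textbf{Step 1:} Let $E = \{q < v\}$. We claim that for every $E'$ with $E \triangle E' \Subset \Omega \times \RR$,
\begin{equation}
\label{sets}
P(E) \le P(E') + 2\Lambda\int_{E \triangle E'}|q - v(\omega)|\,dq\,d\omega.
\end{equation}
Take a pair $(\sigma_0,\sigma)$ as in (\ref{dual}), with compact support in $\Omega$. By the divergence theorem for $\sigma_0e_t - \sigma$, the right-hand side of (\ref{sets}) is at least
\[
\int_\Omega\big(\sigma_0J(v) - v\dive\sigma\big) + \iint(\one_{E'} - \one_E)\big(\sigma_0J'(q) - \dive\sigma + 2\Lambda(q-v)\big)\,dq\,d\omega.
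\]
The last factor is increasing in $q$. Hence the expression does not increase if $E'$ is replaced by the subgraph of $v' \coloneqq v + \int(\one_{E'} - \one_E)\,dq$. Taking the supremum over $(\sigma_0,\sigma)$, we obtain the lower bound $P(\{q < v'\}) + \Lambda\|v'-v\|^2$. Neither term increases when $v'$ is truncated to $[0,\frac15]$, so the claim follows from $\Phi(v) = v$.

\textbf{Step 2:} By Theorem \ref{almost}, $\partial E$ is of class $C^{1,\gamma}$. It meets the vertical line over $\omega$ in the segment between the essential lower and upper limits of $v$ at $\omega$. Suppose that a smooth open set $O \subset E$ touches $\partial E$ at a point where the weighted mean curvature of $\partial O$ is negative.

Assume first that this point is the lower end of the segment. Pushing $O$ slightly outward and adding it to $E$ lowers $P$ by a fixed multiple of the added volume, while $q - v = o(1)$ on the added set. This contradicts (\ref{sets}).

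In the other case, $\partial E$ contains a vertical segment below the point. Then the tangent plane is vertical, and the curvature of $\partial O$ in the vertical direction is nonnegative. So the horizontal slice of $O$ has negative curvature at the point. The downward half-cylinder over this slice lies in $E$ and touches $\partial E$ at the lower end of the segment, which we have just excluded.

The same argument applies to the complement of $E$. Thus $\partial E$ is weighted minimal in the viscosity sense, and hence smooth. By (\ref{jac}), on each component either $\nu_t > 0$ or $\nu_t \equiv 0$. The latter is impossible because $v$ is bounded. Therefore $u$ is a smooth solution of (\ref{eq}).

\textbf{Step 3:} Take a small disk centered on $S \setminus \{\omega^\pm\}$, and let $\tilde v$ be the odd extension of $v$ from its upper half. On the disk, the functional
\[
v' \mapsto \int\sqrt{J(|v'|)^2 + |Dv'|^2} + \Lambda\int(v' - \tilde v)^2
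\]
is convex and invariant under odd reflection, so passing to the odd part does not increase it. On odd functions it is twice the functional on the upper half-disk with boundary term $\int_S|(v')^+|$. There we may replace $v'$ by $\min\{|v'|,\frac15\}$. It follows that $\tilde v$ is a minimizer with respect to compact perturbations. By Steps 1 and 2, $\tilde v$ is smooth, and so $v^+ = 0$. The lower side is treated by reflecting $\frac15 - v$.
\end{proof}

Since $|\sigma| \le 1$, the points $\omega^\pm$ can be cut off at no cost whenever we test (\ref{eq}) with a bounded function. We do so without further comment.

\subsection{A priori estimates}

Let $M$ be the graph over $\Omega$ of a function $u$ as in Lemma \ref{reg}. Let $[s,s'] \subset (t_-,t_+)$. Then
\begin{equation}
\label{curv}
|A_M|(\omega,t) \le \frac{C'}{\min\{\dist(\omega,\{\omega^\pm\}),\, t-s,\, s'-t\}} \qquad \text{for } s < t < s',
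\end{equation}
where $C'$ depends only on $\|k\|_{C^1([s,s'])}$. Indeed, otherwise the usual blow-up at points of almost maximal curvature would give a complete non-flat minimal surface in $\RR^3$ whose Gauss image lies in a closed hemisphere. No such surface exists (see \cite{Oss}).

\begin{lem}
\label{conf}
There exists $\eta > 0$ such that the following hold whenever $\al$ is small, $\Phi(v) = v$, and $\|v - q_*\| \le \eta$:
\begin{itemize}
\item[$(i)$] $|u - t_*| < \ell/2$ outside $B$.
\item[$(ii)$] Let $1 \le s < t_+ - \ell$ and $|s - t_*| \ge \ell$. If $|\omega_3| \le h$ on $\{|u - s| \le \ell/2\}$, then
\begin{equation}
\label{lens}
|\omega_3| \le Ch\big(\omega_1 - \cos(\al/2)\big)
\end{equation}
on $\{u \le s\}$ when $s < t_*$, and on $\{u \ge s\}$ when $s > t_*$.
\item[$(iii)$] Let $s \le t_6$, and suppose that $k(u) \le K$ on $B^-$, with $K \ge 1$. If the number $d \coloneqq CK|\{u < s\} \cap B^-|^{1/2}$ is at most $1$, then $u \ge s - d$ on $B^-$.
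\item[$(iv)$] $u \le t_* + 2\ell$ on $B^+$.
\end{itemize}
\end{lem}

\begin{proof}
\textbf{Step 1:} Test (\ref{eq}) with $\min\{(u-\frac12)_+,\frac32\}$. Since $|k(u)| \le C|v - q_*|$ where $u \ge \frac12$, we get
\[
\int_{\{1/2 < u < 2\}}\sigma\cdot\nabla u \le C(\eta + \al).
\]
The unweighted area element of $M$ is $\sigma\cdot\nabla u + \sigma_0$. Hence $M \cap \{\ell/8 < |t - t_*| < \ell\}$ has area at most $C(\eta+\al)$.

Fix a small $\rho > 0$ and let $\al < \rho$. By (\ref{curv}), a point of $M$ with $|t - t_*| = \ell/4$ and $\dist(\omega,e_1) \ge \rho$ would force this area to be at least $c\rho^2$. So there is no such point if $\eta$ and $\al$ are small. The set $\{\dist(\omega,e_1) \ge \rho\}$ is connected and $\|v - q_*\| \le \eta$, and therefore $|u - t_*| < \ell/4$ on it.

Now let $s = t_* \pm \ell/2$ and $f = \cos(\al/2) - \omega_1 - c(t-s)^2$. For small $c$, (\ref{jac}) gives $\LL f > 0$ on $M \cap \{|t-s| \le \ell/4\}$. If $\rho^2 \le c\ell^2/16$, then $f \le 0$ where $|t - s| = \ell/4$, and also over $\omega^\pm$. By the maximum principle $f \le 0$, so $\{u = s\} \subset B$. As $\Sp^2 \setminus B$ is connected, $(i)$ follows.

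\textbf{Step 2:} Let $\zeta(t) \in [0,1]$ be a smooth cutoff which equals $1$ at $s$ and vanishes at $s \pm \ell/2$. Put
\[
\mu = c\zeta^2/h, \qquad f = \cos(\al/2) - \omega_1 + \mu\omega_3.
\]
By $(i)$, $f \le 0$ on the boundary of $M \cap \{|t-s| \le \ell/2\}$. At a positive interior maximum we have $0 < \mu\omega_3 \le c$, and $\nu$ is parallel to $\nabla f$. There $|\nabla_{\Sp^2}f|^2 = 1 + \mu^2 - (\omega_1 - \mu\omega_3)^2 \ge \mu^2$, so $|\nu_t| \le |\mu'|\omega_3/\mu$. Consequently,
\[
\LL f \ge \omega_1 - \mu\omega_3 - \omega_3\Big(\frac{2\mu'^2}{\mu} + |\mu''| + |k\mu'|\Big) \ge \omega_1 - Cc > 0
\]
for small $c$, a contradiction. The same argument applies to $-\omega_3$. This proves (\ref{lens}) on $\{u = s\}$. The complement of the lens defined by (\ref{lens}) is connected, and $(ii)$ follows.

\textbf{Step 3:} Let $m(s) = |\{u < s\} \cap B^-|$ and $g = \min\{(s-u)_+,h\}$, with $s \le t_6$ and $0 < h \le 1$. Then $g = 0$ on $\partial B^- \setminus \{\omega^\pm\}$. The Sobolev inequality and (\ref{eq}) give
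\[
c\,h\,m(s-h)^{1/2} \le \int_{B^-}|\nabla g| \le m(s) - \int_{B^-}\sigma\cdot\nabla g \le (1+K)m(s).
\]
Iterating with $h = d/2, d/4, \dots$ proves $(iii)$. Since $k \ge -2$ and $|B^+| \le \al^2$, the same argument for $(u-s)_+$ gives $u \le t_* + \ell + C\al$ on $B^+$. This implies $(iv)$.
\end{proof}

\subsection{Existence of solutions}

\begin{prop}
\label{exist}
For every small $\al$ and every admissible $J$ there is a function $u$ as in Lemma \ref{reg}, even in $\omega_2$, such that
\[
\|v - q_*\| \le C\sqrt\al \qquad \text{and} \qquad u \ge t_5 \text{ on } B^-.
\]
\end{prop}

\begin{proof}
Fix an admissible $J_0$ and $\Lambda_0 = \sup|J_0''|$. Let $\A_0$ and $\Phi_0$ correspond to $J_0$, $\Lambda_0$, and the empty slit.

\textbf{Step 1:} We claim that $\Phi_0$ is Fr\'echet differentiable at its fixed point $q_*$. Let $\|\xi\| = 1$ and write $\Phi_0(q_* + \varepsilon\xi) = q_* + \varepsilon\zeta$. Then $\zeta$ minimizes
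\[
\varepsilon^{-2}\int\Big(\sqrt{J_0^2 + \varepsilon^2|D\zeta|^2} - J_0\Big) + \varepsilon^{-2}\int\big(J_0 - J_0(q_*)\big) + \Lambda_0\|\zeta - \xi\|^2,
\]
where $J_0$ is evaluated at $q_* + \varepsilon\zeta$. The middle term is at least $-\frac{\Lambda_0}{2}\|\zeta\|^2$. Comparison with $0$ therefore bounds both $\|\zeta\|$ and the first term. Thus $D\zeta$ is the sum of a field bounded in $L^2$ and a measure of mass $O(\varepsilon)$. By the Sobolev--Poincar\'e inequality on disks of radius $\rho$, the function $\zeta$ is within $C(\rho+\varepsilon)$ in $L^2$ of its mollification at scale $\rho$.

It follows that if $\varepsilon \to 0$ and $\xi \rightharpoonup \xi_\infty$, then $\zeta$ converges strongly along subsequences. By lower semicontinuity and comparison with smooth functions, the limit minimizes
\[
\int\Big(\frac{|\nabla\zeta|^2}{2J_0(q_*)} + \frac12J_0''(q_*)\zeta^2 + \Lambda_0(\zeta^2 - 2\zeta\xi_\infty)\Big).
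\]
This proves the claim. The derivative is the compact operator
\[
2\Lambda_0\big(-J_0(q_*)^{-1}\Delta + J_0''(q_*) + 2\Lambda_0\big)^{-1}.
\]
Now $J_0(q_*)J_0''(q_*) = k'(t_*) = -4$, and $4$ is not an eigenvalue of $-\Delta$ on $\Sp^2$. So $1$ is not an eigenvalue of the derivative.

Let $\mathcal{U}$ be the ball of radius $\eta$ about $q_*$ in the space of $L^2$ functions which are even in $\omega_2$. After decreasing $\eta$, we have
\begin{equation}
\label{nondeg}
\|h - \Phi_0(h)\| \ge c\|h - q_*\| \ \text{ on } \overline{\mathcal{U}}, \qquad \deg(\operatorname{Id} - \Phi_0,\mathcal{U},0) = \pm1.
\end{equation}
Inserting the slit changes $\A_0$ by at most $\al$, and hence changes $\Phi_0$ by at most $C\sqrt\al$. Thus the degree is still $\pm1$ for the slit problem with parameters $(J_0,\Lambda_0)$.

\textbf{Step 2:} Let $v \in \overline{\mathcal{U}}$ be a fixed point for arbitrary $(J,\Lambda)$. Since $\dive\sigma \ge -2$ and $|\sigma| \le 1$, the divergence theorem gives $\int_{B \setminus S}|\dive\sigma| \le C\al$. Outside $B$, the functions $J$ and $J_0$ agree near the values of $v$, by Lemma \ref{conf}$(i)$. The pair $(\sigma_0,\sigma)$ associated with $u$ realizes the supremum in (\ref{dual}) for $v$, and $\dive\sigma = \sigma_0J'(v)$. Using this pair also for the weight $J_0$ and a competitor $v'$, we obtain
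\[
\A_0(v') - \A_0(v) \ge \int\sigma_0\big(J_0(v') - J_0(v) - J_0'(v)(v'-v)\big) - C\al \ge -\frac{\Lambda_0}{2}\|v'-v\|^2 - C\al.
\]
The choice $v' = \Phi_0(v)$ gives $\|v - \Phi_0(v)\|^2 \le C\al$. By (\ref{nondeg}), $\|v - q_*\| \le C\sqrt\al < \eta$.

\textbf{Step 3:} Starting from $(J_0,\Lambda_0)$, we first increase $\Lambda$ and then deform $J_0$ linearly into $J$. By Theorem \ref{LS}, a connected set of fixed points joins the two ends of this path. We show that $u \ge t_5$ on $B^-$ for all of them.

If $J = J_0$, or if $u \ge \frac12$ on $B^-$, then Lemma \ref{conf}$(iii)$ applies with $s = t_6$ and $K \le C$. It gives $u \ge t_6 - C\al \ge t_5$ on $B^-$. In particular, the property holds at the start. It is clearly closed under $L^2$ convergence.

It is also open. Indeed, $k$ is bounded along the path, and near a fixed point with the property the measure of $\{u < t_5\} \cap B^-$ is as small as we wish. Lemma \ref{conf}$(iii)$ with $s = t_5$ then gives $u \ge \frac12$ on $B^-$, and so $u \ge t_5$ there.
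\end{proof}

\section{The limiting cone}

We return to the original weight $I$.

\begin{prop}
\label{limit}
For every small $\al$ there is a continuous function $u \colon \Omega \to [0,\infty)$, even in $\omega_2$, which is a smooth solution of $(\ref{eq})$ in $\{u > 0\}$ and satisfies the following:
\begin{itemize}
\item[$(i)$] $\|v - q_*\| \le C\sqrt\al$, and the graph $M$ of $u$ over $\{u > 0\}$ has finite weighted area;
\item[$(ii)$] $u$ tends to $0$ at the upper side of $S \setminus \{\omega^\pm\}$, and to $\infty$ at the lower side;
\item[$(iii)$] $\dist(\omega,S) \to 0$ as $u(\omega) \to \infty$;
\item[$(iv)$] $\{u < t_5\}$ lies in $L \coloneqq \{0 < \omega_3 < C\al(\omega_1 - \cos(\al/2))\}$, and the unweighted area of $M \cap \{t < t_5\}$ is at most $\al t_5 + C\al^4$.
\end{itemize}
\end{prop}

\begin{proof}
Choose admissible weights $J_j$ which equal $I$ for $1/j \le t \le j$, and let $u_j$ be given by Proposition \ref{exist}. By (\ref{lens}), for $t_* + \ell \le s < j - \ell$ the supremum of $|\omega_3|$ on $\{u_j \ge s\}$ is at most $C\al^2$ times its supremum on $\{u_j \ge s - \ell/2\}$. Hence
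\begin{equation}
\label{top}
\lim_{s \to \infty}\ \limsup_{j \to \infty}\ \sup_{\{u_j \ge s\}}\dist(\omega,S) = 0.
\end{equation}

Fix $i$, and consider the points where $1/i \le u_j \le i$ and $\dist(\omega,\{\omega^\pm\}) \ge 1/i$. We claim that at these points $|\nabla u_j|$ and $1/\dist(\omega,S)$ are bounded uniformly for large $j$.

If not, by (\ref{curv}) the sheets through a sequence of bad points converge to a weighted minimal disk with $\nu_t \ge 0$. Either $\nu_t = 0$ at its center, or the disk touches $S \times \RR$ from one side. In both cases (\ref{jac}) and the strong maximum principle give $\nu_t \equiv 0$. Using (\ref{curv}) repeatedly, we can continue the limit along a whole vertical line $\{\omega\} \times (0,\infty)$. So for any $i'$ and large $j$, the function $u_j$ takes all values in $[1/i',i']$ along a path in $\Omega$ which shrinks to $\omega$. If $\omega \notin S$, this contradicts (\ref{top}). If $\omega \in S$, the path lies in $B^+$ or in $B^-$, and this contradicts Lemma \ref{conf}$(iv)$ or Proposition \ref{exist}.

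By the claim, the truncations of $u_j$ to $[1/i,i]$ are locally equi-Lipschitz away from $\omega^\pm$, and constant in a neighborhood of each side of the slit which does not depend on $j$. A diagonal subsequence converges to a continuous function $u$, which is finite by (\ref{top}). The convergence is smooth where $u > 0$, and $(ii)$, $(iii)$ hold. Equality in (\ref{dual}) and $\dive\sigma \ge -2$ give $\A(v_j) \le C$, and $(i)$ follows.

Next, (\ref{lens}) with $s = t_6$ and $h = \al$ shows, for a suitable $C$, that $\{u_j < t_5\} \subset L$ and that $u_j > t_5$ on the upper arc of $L$. This arc has length at most $\al + C\al^4$, and $|L| \le C\al^4$. Testing (\ref{eq}) on $L$ with $\min\{(u_j - 1/i)_+,\,t_5 - 1/i\}$, we find
\[
\int_{\{1/i < u_j < t_5\}}(\sigma\cdot\nabla u_j + \sigma_0) \le t_5(\al + C\al^4 + 2|L|) + |L|.
\]
We let $j \to \infty$ and then $i \to \infty$ to obtain $(iv)$.
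\end{proof}

Let $E \coloneqq \{t < u(\omega)\} \subset \RR^8$, and denote by $M$ also the cone corresponding to the graph. Away from $\Gamma$ and the axis, $\partial E = M \cup W$. The set $E$ has locally finite perimeter, and its traces on $W$ are $\one_E^+ = 0$ and $\one_E^- = 1$. Hence
\begin{equation}
\label{T}
T \coloneqq \partial\cur{E} + \cur{W} = \cur{M}, \qquad \partial T = \partial\cur{W}.
\end{equation}

Near $S$ we use the coordinates $\omega = (\cos a\cos z,\ \sin a,\ \cos a\sin z)$. The metric is $da^2 + \cos^2a\,dz^2$, and $e_a$, $e_z$ denote the unit coordinate vectors. The slit is $\{z = 0,\ |a| \le \al/2\}$. Below, $o(1)$ refers to the limit $\al \to 0$.

\begin{prop}
\label{strip}
The surface $M \cap \{t \le t_4\}$ is the graph $z = w(a,t)$ of a smooth function over $\{|a| < \al/2,\ 0 < t \le t_4\}$, with $w = 0$ for $a = \pm\al/2$. We have $0 < w \le C\al^3$, $\partial_tw > 0$, and
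\begin{equation}
\label{small}
|\nabla w| + \al|\nabla^2w| + \al^2|\nabla^3w| = o(1).
\end{equation}
Furthermore, if $\psi(a,t)$ denotes the value of $\nu_t$ on this graph, then
\begin{equation}
\label{psi}
|\partial_t\psi| \le \frac{C}{\al}\psi \quad \text{for } t_1 - \al \le t \le t_3 + \al, \qquad\quad w(a,t_1) \le C\al^2w(a,t_2).
\end{equation}
\end{prop}

\begin{proof}
By Proposition \ref{limit}$(iv)$, the area of the cone $M$ in $B_1 \cap \{|y| < \varepsilon\}$ is $O(\varepsilon^4)$. A cutoff argument shows that $M$ is stationary in $\RR^8 \setminus \Gamma$, the axis included.

The map $(a,z,t) \mapsto (a,t)$ is $1$-Lipschitz. By $(ii)$ and $(iv)$, it sends $M \cap \{t < t_5\}$ onto a rectangle of area $\al t_5$. Hence the area of $M$ above any Borel subset of this rectangle exceeds the area of that subset by at most $C\al^4$. Moreover, $0 < z \le C\al^3$ on this part of $M$.

Now consider a ball in $\RR^8$ of radius comparable to $\al$, centered at a point of $\overline M$ with $r = 1$ and $t \le t_4 + \ell/2$. Integrating over the five remaining variables, we see that the area of $M$ in the ball exceeds that of $W$ by at most $o(\al^7)$. We apply Theorem \ref{allard}$(ii)$ along $\Gamma$, and then Theorem \ref{allard}$(i)$ at distance at least $c\al$ from $\Gamma$. Since $M$ lies within $C\al^3$ of $W$, it is a single graph of small slope over $W$. The interior and boundary estimates for the minimal surface equation, at scale $\al$, give (\ref{small}). The inequality $\partial_tw > 0$ is equivalent to $\nu_t > 0$.

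Both $\psi$ and $\omega_3 = \cos a\sin w$ are positive and vanish for $a = \pm\al/2$. By (\ref{jac}) and (\ref{small}), Theorem \ref{harnack} applies to them after a dilation by $1/\al$. This gives the first bound in (\ref{psi}). It also gives $w(a,t_2) \ge ch(1 - 4a^2/\al^2)$, where $h = \sup_aw(a,t_2)$. On the other hand, the proof of Lemma \ref{conf}$(ii)$ applies to $u$ with $s = t_1$ and yields $w(a,t_1) \le Ch(\al^2/4 - a^2)$. The second bound follows.
\end{proof}

\section{A sub-calibration}

Let $\mathcal{O} \coloneqq \RR^8 \setminus (\overline W \cup \{y = 0\})$.

\begin{thm}
\label{sub}
If $\al$ is small, there is a vector field $Z$ on $\mathcal{O}$, with $|Z| \le 1$ and $\dive Z \in L^1_{\mathrm{loc}}(\mathcal{O})$, which is continuous and equal to $\nu$ at the points of $M$, and such that
\[
\dive Z \le 0 \ \text{ in } E, \qquad \dive Z \ge 0 \ \text{ in } \mathcal{O} \setminus E.
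\]
\end{thm}

\begin{proof}
By Proposition \ref{strip}, $\{u < s\} = \{0 < z < w(a,s)\}$ for $0 < s \le t_4$. Where $\max\{t,u\} \le t_3$ we set $\delta \coloneqq z - w(a,t)$. This function has the sign of $u - t$, and $|\delta| \le C\al^3$.

If $t_1 \le u \le t_3$, then $\sigma_0 = \psi(a,u)$, and $|\delta|$ is comparable to $|\int_t^u\psi(a,s)\,ds|$. For such $u$, and for $t \le t_3$, (\ref{psi}) implies
\begin{align}
\sigma_0\min\{|t-u|,\al\} &\le C|\delta|, \label{H1}\\
|\delta| &\le C\sigma_0|t-u| && \text{if } |t-u| \le \al, \label{H2}\\
|\sigma_0 - \psi(a,t)| &\le C|\delta|/\al && \text{if } t \ge t_1, \label{H3}\\
\delta^2 &\le C|\log\al|\int_u^t\psi(a,s)^2(t-s)\,ds && \text{if } t \ge u. \label{H4}
\end{align}
For (\ref{H4}), use that $\psi(a,\cdot)$ is comparable to a constant where $t - s \le \al$, and apply the Cauchy--Schwarz inequality on the rest of the interval.

\textbf{Step 1:} We define two fields. Where $u \ge t_1$, let $Z_1$ be given by (\ref{Z1}). Its divergence is controlled by Lemma \ref{tilt}.

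Extend $\nu = -\nabla\delta/|\nabla\delta|$ off the graph of $w$, the gradient being taken in $\Sp^2 \times \RR$. Translations in $z$ are isometries, so $\D\nu = 0$. Where $u < t_1$, let
\[
Z_1 \coloneqq \nu(a,t_1) - \psi(a,t_1)e_t.
\]
Its component tangent to $\Sp^2$ equals $-\sigma$ on $\{u = t_1\}$, so no divergence concentrates on that set. By (\ref{psi}),
\begin{equation}
\label{sliver}
|\D Z_1| = |\partial_t\psi + k\psi|(a,t_1) \le C\psi(a,t_1)/\al \qquad \text{in } \{u < t_1\}.
\end{equation}

Next, let $\vartheta$ be the unit vector in the direction of $e_a + \cos a\,\partial_aw\,e_z$. It is orthogonal to $\nu$ and $e_t$. Where $\max\{t,u\} \le t_3$, define the unit field
\[
Z_2 \coloneqq \lambda(\nu + \gamma\vartheta), \qquad \gamma \coloneqq -\frac{a\delta}{\al^2}, \qquad \lambda \coloneqq (1+\gamma^2)^{-1/2}.
\]
We have $\vartheta\cdot\nabla\delta = 0$, and $\dive\vartheta = o(1/\al)$ by (\ref{small}). Therefore
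\[
\D Z_2 = -\lambda^3\gamma\,\nu\cdot\nabla\gamma + \lambda^3\vartheta\cdot\nabla\gamma + \lambda\gamma\dive\vartheta = \frac{\delta}{\al^2}\Big(\frac{a^2}{\al^2} - 1 + o(1)\Big).
\]
Thus $\D Z_2$ has the sign of $t - u$, and
\begin{equation}
\label{Z2}
|\D Z_2| \ge \frac{|\delta|}{2\al^2}, \qquad Z_2\cdot e_t = \lambda\psi(a,t), \qquad 0 \le 1 - \lambda \le \frac{\delta^2}{\al^2}.
\end{equation}

Let $\chi(s) = 0$ for $s \le t_2$, $\chi(s) = 1 - ((t_3-s)/\ell)^4$ for $t_2 \le s \le t_3$, and $\chi(s) = 1$ for $s \ge t_3$. Distinguishing whether $(t_3-s)/\ell$ is larger or smaller than $\sqrt\al$, we see that
\begin{equation}
\label{chi}
\chi'/\al \le C\al^{-3/2}(1-\chi) + C\al^{1/2}\chi.
\end{equation}
With $\chi$ evaluated at $\max\{t,u\}$, set
\[
Z_0 \coloneqq \chi Z_1 + (1-\chi)Z_2.
\]
Then $|Z_0| \le 1$, and $Z_0 = \nu$ on $M$. Its divergence has the required sign where $u \ge t_3$ and where $\max\{t,u\} \le t_2$.

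\textbf{Step 2:} We treat the rest of $E$, where $t < u$ and $t_2 < u < t_3$. The part of $Z_2$ tangent to $\Sp^2$ has length $(1 - \lambda^2\psi^2)^{1/2}$, with $\psi = \psi(a,t)$. Hence
\[
\nabla u\cdot(Z_1 - Z_2) \le \frac{|\sigma|}{\sigma_0}\Big(\sqrt{1-\lambda^2\psi^2} - \sqrt{1-\sigma_0^2}\Big) \le \frac{\sigma_0^2 - \lambda^2\psi^2}{2\sigma_0} \le (\sigma_0 - \lambda\psi)_+.
\]
The last quantity is at most $C\al^{-1}\min\{\delta,\sigma_0(u-t)\}$. If $u - t \ge \al$, this follows from (\ref{H1}) upon bounding it by $\sigma_0$. Otherwise it follows from (\ref{H2}), (\ref{H3}), and (\ref{Z2}). By Lemma \ref{tilt}, (\ref{Z2}), and (\ref{chi}),
\[
\D Z_0 \le -\chi\big(c - C\al^{1/2}\big)\sigma_0(u-t) - (1-\chi)\Big(\frac{1}{2\al^2} - \frac{C}{\al^{3/2}}\Big)\delta \le 0.
\]

\textbf{Step 3:} There remains the region
\[
\mathcal{R} \coloneqq \{t > t_2,\ 0 < z < \bar z\}, \qquad \bar t \coloneqq \min\{t,t_3\}, \qquad \bar z \coloneqq w(a,\bar t\,),
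\]
which lies outside $E$. In $\mathcal{R}$ we have $\chi = \chi(t)$. We claim that $(Z_1 - Z_2)\cdot e_t \ge -C|\delta|/\al$ in $\mathcal{R} \cap \{t < t_3\}$. If $u \ge t_1$, the left-hand side is at least $\sigma_0 - \psi - C\sigma_0(t-u)$, and we use (\ref{H1}) and (\ref{H3}). If $u < t_1$, it is at least $-\psi$, and $\al\psi \le C(w(a,t) - w(a,t-\al)) \le C|\delta|$.

The claim, Lemma \ref{tilt}, and (\ref{sliver})--(\ref{chi}) give $\D Z_0 \ge \chi g$ in $\mathcal{R}$, where
\[
g \coloneqq c\,\sigma_0(\bar t - u)\one_{\{u \ge t_1\}} - C\al^{1/2}(\bar z - z) - C\al^{-1}\psi(a,t_1)\one_{\{u < t_1\}}.
\]
The function $g$ may be negative, but we show that
\begin{equation}
\label{F}
F(a,z,t) \coloneqq \int_z^{\bar z}g(a,z',t)\,dz' \ge 0.
\end{equation}
The substitution $z' = w(a,s)$ shows that the first term of $g$ contributes at least $cQ$, where
\[
Q \coloneqq \int_{\max\{u,t_1\}}^{\bar t}\psi(a,s)^2(\bar t - s)\,ds.
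\]
By (\ref{H4}), $(\bar z - z)^2 \le C|\log\al|\,Q$ if $u \ge t_1$. If $u < t_1$, then (\ref{psi}) gives $\bar z \le 2(\bar z - w(a,t_1))$, so that even $\bar z^2 \le C|\log\al|\,Q$. In both cases the second term contributes $o(1)Q$.

The third term contributes only if $u < t_1$. In that case $\al\psi(a,t_1)^2 \le CQ$ and $w(a,t_1) \le C\al^2\bar z$, both by (\ref{psi}). Its contribution is thus bounded in absolute value by
\[
C\al^{-1}\psi(a,t_1)\,w(a,t_1) \le C\al^{1/2}|\log\al|^{1/2}Q.
\]
This proves (\ref{F}) for small $\al$.

Finally, let $Z \coloneqq Z_0 + \chi F\cos a\ e_z$ in $\mathcal{R}$, and $Z \coloneqq Z_0$ elsewhere. The correction is parallel to $e_z$, is Lipschitz in $z$, and vanishes at $z = \bar z$. Hence it creates no singular divergence, and $\D Z = \D Z_0 - \chi g \ge 0$ in $\mathcal{R}$. In $\mathcal{R}$ we have $Z_0\cdot e_z \le -\frac12$ and $0 \le F \le C(\bar z - z) \le 1$. It follows that $|Z| \le 1$, and that the correction tends to zero at $M$.
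\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{free}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T_\al = T$ be the cone defined in (\ref{T}).

\textbf{Step 1:} A compactly supported integral $7$-cycle in $\RR^8$ is the boundary of an integer-valued $BV$ function with compact support. Hence every competitor has the form $\partial\cur{f} + \cur{W}$, where $f$ is integer-valued and $f - \one_E$ has compact support in a ball $B_R$. Its mass in $B_R$ is
\[
|Df|(B_R \setminus W) + \int_{W \cap B_R}|1 + f^+ - f^-|\,d\HH^7.
\]
Drop the absolute value and apply the coarea formula. For $j \neq 1$, either the set $E_j = \{f \ge j\}$ or its complement is compactly contained in $B_R$. Therefore $\int D_{x_3}\one_{E_j} = 0$, which implies
\[
|D\one_{E_j}|(B_R \setminus W) + \int_W(\one_{E_j}^+ - \one_{E_j}^-)\,d\HH^7 \ge 0.
\]
Put $g \coloneqq \one_{E_1} - \one_E$. Since $\one_E^+ = 0$ and $\one_E^- = 1$, the mass of the competitor is at least
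\begin{equation}
\label{mass}
|D\one_{E_1}|(B_R \setminus W) + \int_W(|g^+| + |g^-|)\,d\HH^7.
\end{equation}

\textbf{Step 2:} Let $Z$ be given by Theorem \ref{sub}, so that $g\dive Z \ge 0$. Let $\zeta \colon \RR^8 \to [0,1]$ be Lipschitz and vanish near $\RR^8 \setminus \mathcal{O}$. Apply the divergence theorem to $g\zeta Z_\varepsilon$, where $Z_\varepsilon$ is a mollification of $Z$, and let $\varepsilon \to 0$. Since $|Z_\varepsilon| \le 1$ and $Z_\varepsilon \to \nu$ on $M$, we obtain
\[
|D\one_{E_1}|(B_R \setminus W) - \int_{M \cap B_R}\zeta\,d\HH^7 \ge \int g\zeta\dive Z - \int|g||\nabla\zeta| \ge -\int|g||\nabla\zeta|.
\]
By approximation we may take $\zeta = \min\{1, j\dist(\cdot,\RR^8 \setminus \mathcal{O})\}$. The axis and $\Gamma$ have codimension at least two. Hence, as $j \to \infty$, the last integral converges to $\int_W(|g^+| + |g^-|)\,d\HH^7$. Thus (\ref{mass}) is at least $\HH^7(M \cap B_R)$, and $T$ is area-minimizing.

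\textbf{Step 3:} The current $T$ has multiplicity one. It is smooth outside $\Gamma$ by Proposition \ref{limit} and, at the axis, by the proof of Proposition \ref{strip}. It is smooth up to the two open faces of $\Gamma$ by \cite{HS}. By invariance, a hyperplane containing an open piece of $M$ would contain the edge, and so it would be tangent to $e_t$. This is impossible because $\nu_t > 0$. Hence $(i)$ holds.

Along $M$ we have $t \to \infty$ as we approach a point $(0,y)$ with $y \neq 0$. By Proposition \ref{limit}$(iii)$, every tangent cone at such a point is supported in $\overline W$. It has boundary $\partial\cur{W}$, so it equals $\cur{W}$ by the constancy theorem. This is $(ii)$.

Property $(iii)$ holds by construction, and $(iv)$ follows from (\ref{T}) and the estimate $\|v - q_*\| \le C\sqrt\al$. The last assertion holds because the product of an area-minimizing current with a Euclidean space is area-minimizing.
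\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $T = T_\al \times \cur{\RR^{n-7}}$, let $T^+$ be its restriction to $\{x_2 > 0\}$, and let $\iota$ be the reflection across $\Pi$. By Theorem \ref{main}$(i)$, $T^+$ is not contained in a hyperplane. Since $\nu_t > 0$, the current $T$ has no mass on $\Pi$, and (\ref{T}) gives $T = T^+ - \iota_\#T^+$.

Let $R$ be as in the statement. Then $\iota_\#\partial R = \partial R$, so $R - \iota_\#R$ is a compactly supported cycle. Denoting by $\mathbf{M}$ the mass in a large ball centered at the origin, we conclude that
\[
2\mathbf{M}(T^+) = \mathbf{M}(T) \le \mathbf{M}(T + R - \iota_\#R) \le 2\mathbf{M}(T^+ + R). \qedhere
\]
\end{proof}

\end{document}
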